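\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage{a4wide}

\def\Z{\mathbf{Z}}
\def\Q{\mathbf{Q}}
\def\R{\mathbf{R}}
\def\F{\mathbf{F}}
\def\HH{\mathbf{H}}
\def\PP{\mathbf{P}}
\def\OL{\mathcal{O}}
\def\SL{\mathrm{SL}}
\def\CC{\mathcal{C}}
\def\LL{\mathcal{L}}
\def\cc{\mathfrak{c}}
\def\vv{\mathbf{v}}
\def\wDelta{\widehat{\Delta}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\dv{\operatorname{div}}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{df}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}

\begin{document}

\title{The distribution of cusps over real quadratic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Delta$ be the triangle group of the regular $n$-gon for $n=5,8,10,12$, or more generally a non-arithmetic Fuchsian lattice with a modular embedding over a real quadratic field $K$. Every $\xi\in\PP^1(K)$ is a cusp of $\Delta$, but in general congruences determine neither its orbit nor the element of $\Delta$ that produces it. We find the joint distribution of these data when $\xi$ is ordered by height. The group element equidistributes in the profinite completion of $\Delta$, while the ratio of its bottom entries follows a singular measure. The density of each orbit is given by a constant term of the modular embedding. For the Weierstrass curves in genus two, the densities are explicit ratios of logarithms. Some of them are transcendental in every non-square discriminant other than $5$ and $8$.
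\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the way in which the cusps of a non-arithmetic Fuchsian group sit inside the projective line over its trace field. The basic examples are the triangle groups
$$\Delta_n=\left\langle -I,\ \begin{pmatrix}1&2+2\cos(2\pi/n)\\0&1\end{pmatrix},\ \begin{pmatrix}1&0\\-1&1\end{pmatrix}\right\rangle\subset\SL_2(\OL),$$
where $\OL$ is the ring of integers of $K=\Q(\cos(2\pi/n))$. When $K$ is quadratic, every $\xi\in\PP^1(K)$ is a cusp~\cite{Leu}. Thus $\xi=\gamma\cc$, where $\gamma\in\Delta_n$ and $\cc$ belongs to a finite set of orbit representatives. One can find $\cc$ and $\gamma$ by running a continued fraction algorithm, but no formula for $\gamma$ is known. Our aim is to determine how $\cc$ and $\gamma$ are distributed as $\xi$ varies. We work in the following generality.

\begin{df}\label{defq}
Let $K\subset\R$ be a real quadratic field with conjugation $a\mapsto a'$. A \emph{quadratic group} is a subgroup $\Delta\subset\SL_2(K)$ containing $-I$ such that:
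\begin{enumerate}
\item $\Delta$ is a non-cocompact lattice in $\SL_2(\R)$;
\item $\Delta$ preserves a $\Z$-lattice $M\subset K^2$ of rank four;
\item there is a holomorphic map $\varphi:\HH\to\HH$, not an isometry, with $\varphi(\gamma z)=\gamma'\varphi(z)$ for all $\gamma\in\Delta$.
\end{enumerate}
We regard $M$ and the modular embedding $\varphi$ as part of the data.
\end{df}

The groups $\Delta_5$, $\Delta_8$, $\Delta_{10}$, $\Delta_{12}$ are quadratic, with $M=\OL^2$~\cite{CW}. So is the Veech group of any Teichm\"uller curve with quadratic trace field, after conjugating and adjoining $-I$~\cite{McM03,Mol}.

Embed $K^2$ in $\R^2\oplus\R^2$ by $v\mapsto(v,v')$. A point $\xi\in\PP^1(K)$ is a line in $K^2$, and its \emph{height} $H(\xi)$ is the covolume of $M\cap\xi$ in the real plane that it spans. If $M=\OL^2$ and $K$ has discriminant $D_K$, this is $\sqrt{D_K}$ times the usual height
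$$\sqrt{(a^2+c^2)(a'^2+c'^2)}\big/N(a\OL+c\OL),\qquad \xi=[a:c].$$

By the Schwarz lemma, the $\Delta$-invariant function $\eta(z)=|d\varphi/dz|\cdot\Im z/\Im\varphi(z)$ is less than $1$ everywhere. Hence
$$d\mu=(1-\eta^2)\,y^{-2}\,dx\,dy,\qquad z=x+iy,$$
is a finite positive measure on $V=\Delta\backslash\HH$. Its mass is $(1-\lambda_2)\operatorname{vol}(V)$, where $\lambda_2$ is the second Lyapunov exponent~\cite[\S1]{MZ}.

Let $\cc=g\infty$ be a cusp, with $g\in\SL_2(K)$. Let $w>0$ be the width of $\infty$ for $g^{-1}\Delta g$. By~\cite[Prop.~1.1]{MZ}, we have $w'>0$, and $\varphi_g=g'^{-1}\circ\varphi\circ g$ has an expansion
\begin{equation}\label{fourier}
\varphi_g(z)=\frac{w'}{w}\,z+\sum_{k\ge0}B_k\,e^{2\pi ikz/w},\qquad \Im B_0>0.
\end{equation}

\begin{df}\label{defm}
Let $\nu$ be the covolume of $\{t\in K:g(t,0)^{\mathsf T}\in M\}$ in $K\otimes\R=\R^2$. The \emph{mass} and the \emph{boundary measure} of the cusp are
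$$m(\cc)=\frac{w\Im B_0}{\nu^2},\qquad \sigma=\lim_{y\to0}\frac{\Im\varphi_g(x+iy)\,dx}{w\Im B_0}.$$
\end{df}

The weak limit exists because the measures are positive and their Fourier coefficients converge. It is a $w$-periodic measure on $\R$ which gives each period mass one. The number $m(\cc)$ depends only on the orbit of $\cc$.

\begin{theorem}\label{density}
Let $\cc$ be a cusp of a quadratic group $\Delta$. As $X\to\infty$,
$$\#\{\xi\in\Delta\cc:H(\xi)\le X\}\sim\frac{m(\cc)}{\mu(V)}\,X^2.$$
In particular, $\Delta\cc$ has natural density $m(\cc)/\sum_j m(\cc_j)$ in $\PP^1(K)$, where the $\cc_j$ represent the orbits of cusps.
\end{theorem}

This is a special case of our main theorem, which also describes the group element. Write $|\cdot|$ for the rotation invariant probability measure on $\PP^1(\R)$.

\begin{theorem}\label{main}
Let $\cc=g\infty$ be a cusp of a quadratic group $\Delta$. Let $\Delta_0$ be a subgroup of finite index containing $-I$, and let $\beta\in\Delta$. Let $I_1,I_2\subset\PP^1(\R)$ be arcs and let $J\subset\R$ be a bounded interval. The number of $\pm\gamma\in\Delta_0\beta g$ with
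$$H(\gamma\infty)\le X,\qquad \gamma\infty\in I_1,\qquad \gamma'\infty\in I_2,\qquad \gamma^{-1}\infty\in J$$
is
$$\left(\frac{m(\cc)}{\mu(V)}\cdot\frac{|I_1|\,|I_2|\,\sigma(J)}{[\Delta:\Delta_0]}+o(1)\right)X^2.$$
The measure $\sigma$ has no atoms and is singular with respect to Lebesgue measure.
\end{theorem}

The proof is completed in Section~\ref{limit}. The group $\Delta_0$ need not be a congruence subgroup. For $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ we have $\gamma^{-1}\infty=-d/c$. So the theorem expresses the Fourier coefficients of the modular embedding as limits of Kloosterman averages. For $k\ge1$,
\begin{equation}\label{kloost}
\lim_{X\to\infty}\ \underset{\xi\in\Delta\cc,\ H(\xi)\le X}{\operatorname{average}}\ \exp\left(\frac{2\pi ik\,d}{cw}\right)=\frac{B_k}{2i\Im B_0}.
\end{equation}
For $\SL_2(\Z)$ the analogous limits are zero. For $\Delta_5$ and $k=1$, the limit is $-8\phi^{-3\sqrt5}/\log\phi=-0.6589\ldots$, where $\phi$ is the golden ratio (Remark~\ref{pentagon}).

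Our first application is to $\Delta_n$. A cusp $\xi=\gamma\infty$ determines the first column $(a,c)$ of $\gamma$ up to sign, although $\xi$ has infinitely many primitive representatives in $\OL^2$. Calegari~\cite{Cal} identifies the map $\xi\mapsto\pm(a,c)$ as the main mystery of the quadratic case. McMullen~\cite{CM} studied an invariant $\delta$, which records this column modulo $2$, and an invariant $\kappa$, which records the orbit of a cusp. He asked when they are \emph{congruence}, meaning that they factor through some $\PP^1(\OL/N)$. Calegari answered this by computing the closure $\wDelta$ of $\Delta_n$ in $\SL_2(\widehat{\OL})$. The same closure gives the limiting law of the column.

\begin{theorem}\label{triangle}
Let $n\in\{5,8,10,12\}$, and order the cusps $\xi\in\Delta_n\infty$ by height. The columns $\pm(a,c)$ equidistribute for the invariant probability measure on $\wDelta(1,0)^{\mathsf T}/\pm1$.

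If $n=12$, then among the $\xi$ in any given class of any $\PP^1(\OL/N)$, the values $j$ and $j+3$ of $\delta\in\Z/6\Z$ are equally frequent. Hence no congruence function agrees with $\delta$ on more than half of the orbit.
\end{theorem}

Our second application is to $\kappa$. Let $D>0$ be a non-square discriminant. The Weierstrass curve $W_D$ parametrizes the genus two eigenforms $(S,\omega)$ of discriminant $D$ with a double zero. Its components are Teichm\"uller curves, generated by $L$-shaped billiard tables. By~\cite{McM05}, its cusps correspond to the \emph{prototypes}, which are the $(a,b,c,e)\in\Z^4$ with
$$D=e^2+4bc,\quad b,c>0,\quad c+e<b,\quad 0\le a<\gcd(b,c),\quad \gcd(a,b,c,e)=1.$$
Take $M=H_1(S,\Z)$ inside $H_1(S,\Q)\simeq K^2$. Then $\PP^1(K)$ is the set of periodic directions of $(S,\omega)$, and $\kappa$ assigns to each direction its prototype.

\begin{theorem}\label{weier}
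Let $(S,\omega)$ generate a component of $W_D$. The natural densities of the prototypes on this component are proportional to
$$m(a,b,c,e)=\frac{\sqrt D}{\pi\gcd(b,c)}\,\log\frac{b+\lambda}{b-\lambda},\qquad \lambda=\frac{e+\sqrt D}{2}.$$
If $D\ne5,8$, at least one of these densities is transcendental. The invariant $\kappa$ is congruence if and only if $D=5$ or $D=8$.
\end{theorem}

Here are the first cases with more than one cusp. In all of them $a=0$.
\begin{center}\small
\begin{tabular}{|c|cc|ccc|ccc|}
\hline
$D$&\multicolumn{2}{c|}{$8$}&\multicolumn{3}{c|}{$12$}&\multicolumn{3}{c|}{$13$}\\ \hline
$b,c,e$&$2,1,0$&$1,1,-2$&$3,1,0$&$2,1,-2$&$1,2,-2$&$3,1,1$&$3,1,-1$&$1,1,-3$\\
density&$2/3$&$1/3$&$1/3$&$0.194\ldots$&$0.472\ldots$&$0.566\ldots$&$0.259\ldots$&$0.174\ldots$\\ \hline
\end{tabular}
\end{center}

\begin{remark}
Cusps are more often counted by the size of the column in a single real embedding, that is, by the length of the periodic trajectory. That count is governed by the Eisenstein series of $\Delta$~\cite{Vee,BNRW}, and in that ordering $d/c$ is uniformly distributed~\cite{Good}. The height involves both embeddings, and $\Delta$ has infinite covolume in $\SL_2(\R)^2$.

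The closest earlier work is~\cite{McM22}, which uses the height and the inequality $\eta<1$ to prove that every point of $\PP^1(K)$ is a cusp. The behavior of $\varphi$ at the cusps of $W_D$ is studied in~\cite{Bai,MZ}. What we add there is the interpretation of $\Im B_0$ as a density.
\end{remark}

We do not characterize or count the cusps of $\Delta_n$ when $[K:\Q]>2$; see~\cite{Win} for the state of that problem. In every degree, however, we have the following qualitative form of Theorem~\ref{main}. It adds the infinite places to the adelic description of the cusps that follows from~\cite{Cal}.

\begin{theorem}\label{weak}
For every $n$, each orbit of cusps of each finite index subgroup of $\Delta_n$ is dense in $\PP^1(K\otimes\R)$. Consequently, the closure of $\Delta_n\infty$ in $\PP^1(\mathbf{A}_K)$ is $\PP^1(K\otimes\R)\times\wDelta\infty$.
\end{theorem}

The proof of Theorem~\ref{main} has three steps. Rational points repel each other, so any limit of the counting measures has a bounded density after smoothing (Section~\ref{prelim}). An exact mean value formula computes an average of this density (Section~\ref{mean}). An ergodicity theorem shows that the density is constant (Section~\ref{ergodic}).

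\section{Some preliminaries}\label{prelim}

Until Section~\ref{higher}, $\Delta$ is a quadratic group. Put $G=\SL_2(\R)$. For $z\in\HH$ and a non-zero vector $v=(a,c)^{\mathsf T}\in\R^2$, let
$$P(z,v)=\frac{\Im z}{|cz-a|^2}.$$
Then $P(gz,gv)=P(z,v)$ for $g\in G$, and $P(i,v)=\|v\|^{-2}$. As a function of $v$, $1/P(z,v)$ is a positive definite quadratic form of determinant one. As a function of $z$, $P$ is harmonic, and the hyperbolic gradient of $\log P$ has length one. For $\theta\in\PP^1(\R)$ we define $P(z,\theta)$ using a unit vector on the line $\theta$. This is the Poisson kernel for the rotation invariant probability measure $d\theta$.

\subsection{The cone}
Let $\CC$ be the set of pairs $\vv=(v_1,v_2)$ of non-zero vectors in $\R^2$, where $(v_1,v_2)$ is identified with $(t_1v_1,t_2v_2)$ whenever $|t_1t_2|=1$. Coordinates on $\CC$ are the two directions $\theta_1,\theta_2\in\PP^1(\R)$ and the number $\rho=\|v_1\|^2\|v_2\|^2$. The measure
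$$d\LL=d\theta_1\,d\theta_2\,d\rho$$
is invariant under $G\times G$. For $t>0$, let $t\vv$ be the point obtained by multiplying $\rho$ by $t$. This scaling commutes with $G\times G$. We let $\gamma\in\Delta$ act on $\CC$ by $(\gamma,\gamma')$. The function
$$Y(z,\vv)=P(z,v_1)\,P(\varphi(z),v_2)$$
satisfies $Y(\gamma z,\gamma\vv)=Y(z,\vv)$ and $Y(z,t\vv)=t^{-1}Y(z,\vv)$. Moving $(z,\varphi(z))$ to $(i,i)$ shows that, for $f\in C_c(0,\infty)$,
\begin{equation}\label{conemean}
\int_\CC f(Y(z,\vv))\,d\LL=\int_0^\infty f(t)\,\frac{dt}{t^2}=:A(f).
\end{equation}

For $\xi\in\PP^1(K)$, let $\vv(\xi)\in\CC$ have coordinates $(\xi,\xi',H(\xi)^2)$. Equivalently, $\vv(\xi)=(v_1,v_2)$ when $M\cap\xi$ has covolume one with respect to the basis $(v_1,0)$, $(0,v_2)$ of its span. Since $\Delta$ preserves $M$, we have $\vv(\gamma\xi)=\gamma\vv(\xi)$. We write $Y(z,\xi)$ for $Y(z,\vv(\xi))$.

\begin{lemma}\label{repel}
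There is a constant $C$ with the following properties for all $R>0$.
\begin{enumerate}
\item For any arcs $I_1,I_2$, at most $1+CR\,|I_1||I_2|$ points $\xi\in\PP^1(K)$ satisfy $H(\xi)^2\le R$ and $(\xi,\xi')\in I_1\times I_2$.
\item For any $z\in\HH$, at most $1+CR$ points $\xi$ satisfy $Y(z,\xi)\ge1/R$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\xi\ne\zeta$, with $\vv(\xi)=(v_1,v_2)$ and $\vv(\zeta)=(u_1,u_2)$. Computing the covolume of the sublattice $(M\cap\xi)\oplus(M\cap\zeta)$ of $M$ gives
\begin{equation}\label{liouville}
|\det(v_1,u_1)\det(v_2,u_2)|\ge\operatorname{covol}(M).
\end{equation}
If both points are as in (1), the left side is at most $\pi^2R|I_1||I_2|$. Put $C=\pi^2/\operatorname{covol}(M)$, and cut $I_1$ into $1+\lfloor CR|I_1||I_2|\rfloor$ equal arcs. Each of the resulting boxes contains at most one point, which proves (1).

For (2), move all the $\vv(\xi)$ by an element of $G\times G$ taking $(z,\varphi(z))$ to $(i,i)$. This preserves~\eqref{liouville} and turns $1/Y(z,\xi)$ into the coordinate $\rho$. The same argument now applies with $I_1=I_2=\PP^1(\R)$.
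\end{proof}

We recall the proof of the following result from~\cite{McM22}.

\begin{lemma}[McMullen]\label{allcusps}
Every $\xi\in\PP^1(K)$ is a cusp of $\Delta$.
\end{lemma}

\begin{proof}
Along a unit speed geodesic ray ending at $\xi$, the derivative of $\log Y(z,\xi)$ is at least $1-\eta$. If $\xi$ is not a cusp, the ray spends infinite time over a compact subset of $V$, so $Y(z,\xi)\to\infty$. But Lemma~\ref{repel} and the invariance of $Y$ show that $Y(z,\xi)$ is bounded over any compact subset of $V$.
\end{proof}

\section{The mean value formula}\label{mean}

Fix a cusp $\cc=g\infty$ and put $h=\Im\varphi_g$. This is a positive harmonic function on the cylinder $\HH/w\Z$. From the definitions,
\begin{equation}\label{Ycusp}
Y(gz,\cc)=\frac{y\,h(z)}{\nu^2},\qquad \eta(gz)=\frac{y\,|\nabla h(z)|}{h(z)}.
\end{equation}
In this section, gradients and divergences are Euclidean.

\begin{lemma}\label{proper}
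The function $yh(x+iy)$ is increasing in $y$, and it tends to zero uniformly in $x$ as $y\to0$. The measure $\sigma$ has no atoms and is singular.
\end{lemma}

\begin{proof}
By~\eqref{Ycusp}, $y\,\partial_y\log(yh)\ge1-\eta(gz)>0$. If $gx$ is not a cusp, the vertical ray ending at $x$ spends infinite time over a compact subset of $V$, and so $yh\to0$ along it. If $gx$ is a cusp, then $x\in K$, and the expansion~\eqref{fourier} at that cusp shows that $\varphi_g(x+iy)\to x'\in\R$. Again $yh\to0$. The convergence is uniform by Dini's theorem.

The function $h-w'y/w$ is the Poisson integral of a positive multiple of $\sigma$. An atom at $x$ would keep $yh(x+iy)$ away from zero, so there are none.

The map $\varphi$ has finite non-tangential limits $\varphi(\theta)$ almost everywhere. By Fatou's theorem, $\sigma$ is singular provided that almost none of these limits lie in $\HH$. The set where $\varphi(\theta)\in\HH$ is $\Delta$-invariant, so it is null or conull. Suppose that it is conull. Since $\Delta$ acts ergodically on pairs of boundary points, the hyperbolic distance from $\varphi(\theta)$ to $\varphi(\tilde\theta)$ is almost everywhere constant. There are arbitrarily small balls whose preimages have positive measure, so the constant is zero. Then $\varphi$ is constant, contrary to~\eqref{fourier}.
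\end{proof}

The case $\psi=1$ of the next lemma is an analogue of Siegel's mean value theorem.

\begin{lemma}\label{siegel}
Let $f\in C_c(0,\infty)$, and let $\psi$ be a trigonometric polynomial of period $w$. Then
$$\lim_{R\to\infty}\frac1R\int_{\HH/w\Z}\psi(x)\,f\big(R\,Y(gz,\cc)\big)\,d\mu(gz)=m(\cc)\,A(f)\int_0^w\psi\,d\sigma.$$
If $\psi=1$, equality holds for every $R>0$, without the limit.
\end{lemma}

\begin{proof}
The vector field $\mathbf{J}=h\nabla y-y\nabla h=(-yh_x,\ h-yh_y)$ has zero divergence, because $y$ and $h$ are harmonic. Moreover,
$$\mathbf{J}\cdot\nabla(yh)=h^2-y^2|\nabla h|^2=h^2\big(1-\eta(gz)^2\big).$$
Put $\Psi(s)=\int_0^{Rs/\nu^2}f(t)t^{-2}\,dt$. Then
$$\dv\big(\Psi(yh)\,\mathbf{J}\big)\,dx\,dy=\frac{\nu^2}{R}\,f\big(R\,Y(gz,\cc)\big)\,d\mu(gz).$$
Fix $y_0>0$. By Lemma~\ref{proper}, $\Psi(yh)$ vanishes near $y=0$. Once $R$ is large, it equals $A(f)$ for all $y\ge y_0$. Integrating by parts over $0<y<y_0$ gives
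$$\frac{\nu^2}{R}\int\psi\,f(RY)\,d\mu=A(f)\int_{y=y_0}\psi\,(h-yh_y)\,dx+\iint_{y<y_0}\Psi(yh)\,\psi_x\,yh_x\,dx\,dy.$$
We have $|yh_x|\le h$ and $\int_0^wh\,dx=w'y+w\Im B_0$. Hence the double integral is $O(y_0)$ for $y_0\le1$, uniformly in $R$. By~\eqref{fourier}, the integral over $y=y_0$ tends to $w\Im B_0\int_0^w\psi\,d\sigma$ as $y_0\to0$. Letting $R\to\infty$ and then $y_0\to0$ proves the formula.

If $\psi=1$, fix $R$ and take $y_0$ large. The double integral vanishes, and the other integral is exactly $w\Im B_0$.
\end{proof}

\section{The action on the cone}\label{ergodic}

\begin{theorem}\label{erg}
Every bounded measurable $\Delta$-invariant function on $\CC$ is constant $\LL$-almost everywhere.
\end{theorem}

We first remove the dependence on $\rho$ and then the dependence on $(\theta_1,\theta_2)$. Let
$$W=\Delta\backslash\big(G\times(\R^2\setminus0)\big),\qquad \gamma(g,u)=(\gamma g,\gamma'u).$$
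In this section $g$ denotes a variable element of $G$. The group $G$ acts on $W$ by right multiplication on the first factor, preserving the infinite measure $dg\,du$. Write
$$n_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad \bar n_s=\begin{pmatrix}1&0\\s&1\end{pmatrix},\qquad a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix}.$$

\begin{lemma}\label{recur}
Let $E\subset W$ be measurable. For almost every $p\in E$, there are infinitely many positive integers $T$ with $pn_T\in E$.
\end{lemma}

\begin{proof}
By the Halmos recurrence theorem, it is enough to rule out a set $E$ of positive measure whose translates $En_k$, $k\ge0$, are disjoint. The function $\ell(g,u)=1/P(\varphi(gi),u)$ is well defined on $W$. The set $\{\ell\le L\}$ has measure $\pi L\operatorname{vol}(\Delta\backslash G)$, because its fibers over $\Delta\backslash G$ are ellipses of area $\pi L$.

Choose $\alpha<1$ larger than the mean of $\eta$ over $V$. Apply the ergodic theorem to the geodesic flow, and then Egorov's theorem. After shrinking $E$, we may assume that $\ell\le L$ on $E$ and that
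$$\int_0^t\eta(ga_si)\,ds\le\alpha t\qquad\text{for all }(g,u)\in E\text{ and }t\ge t_0.$$
For $0\le k\le e^t$ we have $n_ka_t=a_tn_{ke^{-t}}$, so $gn_ka_ti$ is within distance $1$ of $ga_ti$. The hyperbolic gradient of $z\mapsto\log P(\varphi(z),u)$ has length $\eta(z)$. Therefore $\ell\le Le^{1+\alpha t}$ on $En_ka_t$. We have placed at least $e^t$ disjoint translates of $E$ in a set of measure $O(e^{\alpha t})$, which is impossible for large $t$.
\end{proof}

The next step is a simple instance of the shearing argument of Ratner~\cite{Rat}.

\begin{lemma}\label{shear}
A bounded measurable $\Delta$-invariant function $F$ on $\CC$ agrees almost everywhere with a function of $(\theta_1,\theta_2)$.
\end{lemma}

\begin{proof}
We may assume that $F$ is Borel and strictly invariant, and we view it as a function $F(v,u)$ of two vectors. For $(g,u)\in W$, put $F_{g,u}(p,q)=F\big(g(p,q)^{\mathsf T},u\big)$ and
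$$\varepsilon_T(g,u)=\int_1^3\!\!\int_0^1\big|F_{g,u}(p,q/T)-F_{g,u}(p,0)\big|\,dq\,dp.$$
Let $\Phi(g,u)\in L^1[1,3]$ be the function $p\mapsto F_{g,u}(p,0)$. Since $F_{g,u}(p,ps)=F_{g\bar n_s,u}(p,0)$, the substitution $s=q/(pT)$ gives
$$\varepsilon_T(g,u)\le3T\int_0^{1/T}\big\|\Phi(g\bar n_s,u)-\Phi(g,u)\big\|_1\,ds.$$
Apply the Lebesgue differentiation theorem for $L^1[1,3]$-valued functions along each orbit of $\bar n_s$. With Fubini's theorem, it shows that $\varepsilon_T\to0$ almost everywhere on $W$.

By Egorov's theorem, $W$ is, up to a null set, a countable union of sets on each of which $\varepsilon_T\to0$ uniformly as $T\to\infty$ through the integers. By Lemma~\ref{recur}, for almost every $(g,u)$ there is therefore a sequence $T\to\infty$ along which both $\varepsilon_T(g,u)$ and $\varepsilon_T(gn_T,u)$ tend to zero. Now
$$F_{gn_T,u}(p,q/T)=F_{g,u}(p+q,q/T),\qquad F_{gn_T,u}(p,0)=F_{g,u}(p,0).$$
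The triangle inequality gives
$$\int_1^2\!\!\int_0^1\big|F_{g,u}(p+q,0)-F_{g,u}(p,0)\big|\,dq\,dp\le\varepsilon_T(g,u)+\varepsilon_T(gn_T,u),$$
so the left side is zero. Thus, for almost every $(v,u)$, the function $p\mapsto F(pv,u)$ is almost everywhere constant on $[1,2]$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{erg}]
By Lemma~\ref{shear}, we may consider a real function $F(\theta_1,\theta_2)$. The argument is that of Garnett's Liouville theorem for foliations~\cite{Gar}. Put
$$U(z,\theta)=\int P(z,\theta_1)F(\theta_1,\theta)\,d\theta_1,\qquad Q(z,\theta)=P(\varphi(z),\theta).$$
Both functions are harmonic in $z$, and $U(\gamma z,\gamma'\theta)=U(z,\theta)$ for $\gamma\in\Delta$. Using hyperbolic gradients in $z$, define
$$\mathbf{X}(z)=\int\big(\nabla(U^2)-U^2\,\nabla\log Q\big)\,Q(z,\theta)\,d\theta.$$
The element $\gamma'$ carries the probability measure $Q(z,\theta)\,d\theta$ to $Q(\gamma z,\theta)\,d\theta$, and $Q(\gamma z,\gamma'\theta)/Q(z,\theta)$ is independent of $z$. So $\mathbf{X}$ descends to $V$. It is bounded, because bounded harmonic functions have bounded hyperbolic gradient and $|\nabla\log Q|<1$. Its divergence is
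$$\dv\mathbf{X}=2\int|\nabla U|^2\,Q\,d\theta\ge0.$$
Truncate $V$ along closed horocycles whose lengths tend to zero. The divergence theorem shows that $\dv\mathbf{X}$ has integral zero. Hence $U$ is independent of $z$, and $F$ depends only on $\theta_2$.

Let $U_2$ be the Poisson extension of this function of $\theta_2$. Then $U_2\circ\varphi$ is a bounded harmonic function on $V$, and hence is constant. Since $\varphi$ is an open map, $U_2$ is constant, and so is $F$.
\end{proof}

\section{The limiting distribution}\label{limit}

\begin{proof}[Proof of Theorem~\ref{main}]
The assertions about $\sigma$ were proved in Lemma~\ref{proper}. The group $\Delta_0$ is itself quadratic. Replacing $(\Delta,g)$ by $(\Delta_0,\beta g)$ leaves $\varphi_g$ and $\nu$ unchanged. It therefore preserves the measure $m(\cc)\sigma$ on $\R$, and it multiplies $\mu(V)$ by $[\Delta:\Delta_0]$. So we may assume that $\Delta_0=\Delta$ and $\beta=I$.

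For each $\xi\in\Delta\cc$, choose $\gamma_\xi=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Delta g$ with $\gamma_\xi\infty=\xi$. It is unique up to right multiplication by $\pm n_{kw}$ with $k\in\Z$. So $\bar\xi=\gamma_\xi^{-1}\infty$ is well defined in $\R/w\Z$. (If $\xi=\infty$, put $\bar\xi=0$.) Both $\cc$ and $\infty$ are cusps. Hence only finitely many columns $(a,c)$ lie in any bounded set, and the non-zero values of $|c|$ are bounded below. As $\xi$ leaves finite sets, it follows that
\begin{equation}\label{close}
|\gamma_\xi^{-1}z-\gamma_\xi^{-1}\infty|=\frac{1}{|c|\,|cz-a|}\longrightarrow0\qquad\text{for each }z\in\HH.
\end{equation}
For fixed $\gamma\in\Delta$, both $\bar\xi$ and $\overline{\gamma\xi}$ are thus close to $\gamma_\xi^{-1}\gamma^{-1}i$ modulo $w$. Hence $\overline{\gamma\xi}-\bar\xi\to0$.

Let $\psi\ge0$ be a trigonometric polynomial of period $w$. For $R\ge1$, define a measure $N_R$ on $\CC$ by
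$$\int F\,dN_R=\frac1R\sum_{\xi\in\Delta\cc}\psi(\bar\xi)\,F\big(R^{-1}\vv(\xi)\big).$$
By Lemma~\ref{repel}, these measures are uniformly bounded on compact sets. Let $N$ be a vague limit along a sequence $R\to\infty$. It is $\Delta$-invariant, because $\psi(\overline{\gamma\xi})-\psi(\bar\xi)\to0$.

We claim that $N$ is a multiple of $\LL$. For open arcs $I_1,I_2$, Lemma~\ref{repel} gives
\begin{equation}\label{dominate}
N\big(I_1\times I_2\times(0,r)\big)\le C\|\psi\|_\infty\,r\,|I_1||I_2|.
\end{equation}
Take a non-negative $\chi\in C_c(0,\infty)$, and let $N^\chi=\int\chi(t)\,t_*N\,dt$, where $t_*$ is push-forward under scaling. The slice of $N^\chi$ at level $\rho$ gives a box $I_1\times I_2$ the mass
$$\int_{I_1\times I_2\times(0,\infty)}\chi(\rho/\rho_0)\,\rho_0^{-1}\,dN(\theta_1,\theta_2,\rho_0).$$
Only values of $\rho_0$ comparable to $\rho$ contribute. By~\eqref{dominate}, this mass is $O(|I_1||I_2|)$, uniformly in $\rho$. So $N^\chi$ has a bounded $\Delta$-invariant density with respect to $\LL$, which is constant by Theorem~\ref{erg}. Letting $\chi$ approach the point mass at $1$, we obtain $N=c_0\LL$ for some $c_0\ge0$.

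To find $c_0$, take a non-negative $f\in C_c(0,\infty)$ with $A(f)=1$, and put
$$E_R(z)=\frac1R\sum_{\xi\in\Delta\cc}\psi\big(\Re\gamma_\xi^{-1}z\big)\,f\big(R\,Y(z,\xi)\big).$$
This is a function on $V$. By~\eqref{close} and~\eqref{conemean}, it converges pointwise to $c_0$ along our sequence. By Lemma~\ref{repel}(2), it is bounded uniformly in $z$ and in $R\ge1$. Hence $\int_VE_R\,d\mu\to c_0\,\mu(V)$. On the other hand, unfolding turns $\int_VE_R\,d\mu$ into the expression in Lemma~\ref{siegel}. Therefore
$$c_0=\frac{m(\cc)}{\mu(V)}\int_0^w\psi\,d\sigma.$$
This value does not depend on the sequence, so $N_R\to c_0\LL$ as $R\to\infty$.

By Lemma~\ref{repel}, $N_R(\{\rho\le\epsilon\})=O(\epsilon+1/R)$. We may therefore evaluate the limit on $I_1\times I_2\times(0,1]$. With $R=X^2$, this gives
$$\frac1{X^2}\sum_{\substack{\xi\in\Delta\cc,\ H(\xi)\le X\\(\xi,\xi')\in I_1\times I_2}}\psi(\bar\xi)\longrightarrow\frac{m(\cc)}{\mu(V)}\,|I_1||I_2|\int_0^w\psi\,d\sigma.$$
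By linearity and uniform approximation, the same holds for all continuous $\psi$ on $\R/w\Z$. Since $\sigma$ has no atoms, it also holds for indicator functions of intervals. Cutting $J$ into pieces shorter than $w$ completes the proof.
\end{proof}

Theorem~\ref{density} follows by taking $\Delta_0=\Delta$, $I_1=I_2=\PP^1(\R)$ and $J=[0,w)$, and using Lemma~\ref{allcusps}. Formula~\eqref{kloost} follows by reading off the Fourier coefficients of $\sigma$ from~\eqref{fourier}.

\begin{remark}\label{pentagon}
When $M=\OL^2$, we may sum Theorem~\ref{density} over the orbits and compare with Schanuel's count~\cite{Sch,Pey}. The result is a class number formula:
$$\frac{1}{\mu(V)}\sum_jm(\cc_j)=\frac{\pi^2h_KR_K}{D_K^2\,\zeta_K(2)},$$
where $h_K$ and $R_K$ are the class number and the regulator.

For $\Delta_5$ this can be checked independently. Here $w=\phi^2$, $\nu^2=5$ and $\mu(V)=2\pi/5$. Let $t$ be the coordinate on $V$ taking the values $0,1,\infty$ at the points of order $\infty,2,5$. The classical expansions of the Schwarz triangle maps (see~\cite{Wol}) are
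$$\frac{2\pi iz}{w}=\log\frac{t}{C_-}+\frac{79}{200}\,t+\cdots,\qquad \frac{2\pi i\varphi(z)}{w'}=\log\frac{t}{C_+}+\frac{91}{200}\,t+\cdots,$$
with $C_\pm=1600\sqrt5\,\phi^{\pm3\sqrt5}$. They give $m(\infty)=3\log\phi/(\pi\sqrt5)$. Since $\zeta_K(2)=2\pi^4/(75\sqrt5)$, both sides of the class number formula equal $3\sqrt5\log\phi/(2\pi^2)$. The same expansions give $B_1/(2i\Im B_0)=-8\phi^{-3\sqrt5}/\log\phi$.
\end{remark}

\section{The invariants $\delta$ and $\kappa$}

\subsection{Triangle groups}
For $n=12$, the image of $\Delta_n$ modulo $2$ is the dihedral group of maps $j\mapsto\pm j+k$ of $\Z/6\Z$. Writing $\bar\gamma$ for the image of $\gamma$, one has $\delta(\gamma\infty)=\bar\gamma(0)$; see~\cite{CM} and~\cite[\S6]{Cal}.

\begin{proof}[Proof of Theorem~\ref{triangle}]
Let $N$ be even, and let $\Delta(N)$ be the kernel of reduction modulo $N$ on $\Delta=\Delta_n$. Normalize $\gamma_\xi$ by requiring $\gamma_\xi^{-1}\infty\in[0,w)$. Theorem~\ref{main}, with $g=I$ and $\Delta_0=\pm\Delta(N)$, shows that $\gamma_\xi$ equidistributes in the finite group $\Delta/\Delta_0$. Taking first columns and varying $N$ gives the first assertion.

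Let $n=12$. It is shown in~\cite[\S6]{Cal}, following~\cite[Thm~1.13]{CM}, that some $\beta\in\Delta$ is upper triangular modulo $N$ and has $\bar\beta(0)=3$. Right multiplication by $\beta$ permutes $\Delta/\Delta_0$. It preserves $\gamma\infty\in\PP^1(\OL/N)$, and it changes $\bar\gamma(0)$ to $\bar\gamma(3)=\bar\gamma(0)+3$. This gives the second assertion.
\end{proof}

\subsection{Weierstrass curves}
Identify $H_1(S,\Q)$ with $K^2$ so that the intersection form is the trace of the determinant. By~\cite{McM03}, the Jacobians of the surfaces $S_z$ in the Teichm\"uller disc of $(S,\omega)$ trace out the graph $(z,\varphi(z))$ of a modular embedding. The squared Hodge norm of $(v_1,v_2)\in H_1(S_z,\R)=\R^2\oplus\R^2$ is then
$$P(z,v_1)^{-1}+P(\varphi(z),v_2)^{-1}.$$
Consequently, $1/Y(z,\xi)$ is the squared covolume of $M\cap\xi$ for the Hodge norm.

\begin{lemma}\label{massW}
The cusp with prototype $(a,b,c,e)$ has the mass stated in Theorem~\ref{weier}.
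\end{lemma}

\begin{proof}
We use the following description from~\cite{McM05}. Up to a linear map, the surface is a union of two horizontal cylinders, with circumferences $r_1=\lambda<r_2=b$ and heights $\lambda$ and $c$. The stabilizer of the cusp is generated, up to sign, by the multitwist with twisting numbers
$$k_1=b/\gcd(b,c),\qquad k_2=c/\gcd(b,c).$$
The core curves $A_1,A_2$ form a basis of $M\cap\cc$. Complete them to a symplectic basis, and let $\Pi$ be the period matrix of $S_{gz}$. The Gram matrix of $A_1,A_2$ for the Hodge norm is $(\Im\Pi)^{-1}$, so $Y(gz,\cc)=\det\Im\Pi$.

Put $s=y/w$, and scale $\omega$ on $S_{gz}$ so that its periods on $A_1,A_2$ remain $r_1,r_2$. The cylinders then have moduli $k_js$ and heights $k_jsr_j$. These heights are the imaginary parts of the periods of $\omega$ on the dual cycles, so
$$\Im\Pi\begin{pmatrix}r_1\\r_2\end{pmatrix}=\begin{pmatrix}k_1sr_1\\k_2sr_2\end{pmatrix}.$$
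Solving for the diagonal entries in terms of $\tau=\Im\Pi_{12}$, we find
$$\det\Im\Pi=k_1k_2s^2-\tau s\left(\frac{k_1r_1}{r_2}+\frac{k_2r_2}{r_1}\right)=k_1k_2s^2-\frac{\sqrt D}{\gcd(b,c)}\,\tau s,$$
since $\lambda+bc/\lambda=\sqrt D$. By~\eqref{fourier} and~\eqref{Ycusp}, we also have $Y(gz,\cc)=ww's^2/\nu^2+m(\cc)s+o(1)$ as $s\to\infty$. It remains to find the limit of $\tau$.

As $s\to\infty$, the surface degenerates to a rational curve with two nodes. Choose a coordinate $u$ on its normalization in which the hyperelliptic involution is $u\mapsto-u$ and the double zero is at $\infty$. The nodes identify $p_j$ with $-p_j$, and the normalized differentials converge to
$$\omega_j=\frac1{2\pi i}\left(\frac1{u-p_j}-\frac1{u+p_j}\right)du.$$
The form $r_1\omega_1+r_2\omega_2$ vanishes at $\infty$, so $r_1p_1+r_2p_2=0$. By the standard degeneration formulas~\cite[Ch.~III]{Fay}, $\Pi_{12}$ tends to
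$$\pm\int_{-p_2}^{p_2}\omega_1=\pm\frac1{2\pi i}\log\left(\frac{p_2-p_1}{p_2+p_1}\right)^2.$$
Hence $\tau\to\pm\pi^{-1}\log\big((r_2+r_1)/(r_2-r_1)\big)$. Compare the coefficients of $s$ in the two expressions for $Y(gz,\cc)$. The sign is determined by $m(\cc)>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{weier}]
The first assertion follows from Theorem~\ref{density} and Lemma~\ref{massW}. Each density is a ratio of logarithms of algebraic numbers. By the Gelfond--Schneider theorem, it is rational or transcendental.

For a prototype, put $\alpha=(b+\lambda)/(b-\lambda)>1$. Then
$$N_{K/\Q}(\alpha)=\frac{b-c+e}{b-c-e},$$
so $\log|N_{K/\Q}(\alpha)|$ has the same sign (positive, negative or zero) as $e(b-c)$. Suppose that all the densities on a component are rational. Then any two of its numbers $\alpha$ have a common positive power, so this sign is constant on the component. We show that it is not constant when $D\ge12$.

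By~\cite{McM05}, $W_D$ is connected unless $D\equiv1\bmod8$. In that case it has two components, distinguished by
$$\frac{e-f}{2}+(c+1)(a+b+ab)\bmod2,$$
where $f$ is the conductor of $D$. Write $[e]$ for $(0,(D-e^2)/4,1,e)$. Each pair below consists of prototypes with different signs on the same component.
\begin{enumerate}
\item For $D\equiv0\bmod4$ and $D\ge12$, take $[0]$ and $[-2]$.
\item For $D\equiv5\bmod8$ and $D\ge13$, take $[1]$ and $[-1]$.
\item For $D\equiv1\bmod8$ and $D\ge17$, take $[1]$ and $[-3]$ on one component. On the other, take $[3]$ and $[-1]$ if $D\ge33$, and take $(0,1,2,-3)$ and $[-1]$ if $D=17$.
\end{enumerate}
So some density is transcendental whenever $D\ne5,8$.

Next we check that every congruence set has rational density. After rescaling $M$ and enlarging the modulus $N$, we may assume that $N\OL^2\subset M\subset\OL^2$. The ratio of the heights defined by $M$ and by $\OL^2$ is the integer $[\OL^2\cap\xi:M\cap\xi]$, which depends only on $\xi$ modulo $N$. For the height defined by $\OL^2$, every class in $\PP^1(\OL/N)$ contains $(c_N+o(1))X^2$ points of height at most $X$, with the same constant $c_N>0$~\cite{Pey}. The densities of the classes for $H$ are therefore rational. It follows that $\kappa$ is not congruence when $D\ne5,8$.

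For $D=5$ there is only one cusp. For $D=8$, the curve is generated by the regular octagon, so the group is conjugate to $\Delta_8$ over $K$. There $\kappa$ is congruence by~\cite{CM,Cal}.
\end{proof}

\section{The closure of the cusps when $[K:\Q]$ is arbitrary}\label{higher}

In higher degree, the function $h$ of Section~\ref{mean} becomes a product of several harmonic functions, and the proof of Lemma~\ref{siegel} fails. Theorem~\ref{weak} needs a different argument. The use of congruences to make eigenvalues independent is modeled on the generic elements of Prasad and Rapinchuk~\cite{PR}.

\begin{proof}[Proof of Theorem~\ref{weak}]
Let $\iota_1=\mathrm{id},\iota_2,\dots,\iota_d$ be the automorphisms of the Galois field $K\subset\R$, so that $\PP^1(K\otimes\R)=\PP^1(\R)^d$. Let $\Delta_0$ have finite index in $\Delta_n$, and let $Z\subset\PP^1(\R)^d$ be the closure of one of its orbits of cusps. Under the powers of a parabolic element, every point converges to the corresponding cusp. So every non-empty closed invariant set contains $Z$.

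Fix $j\ne1$. The group $\iota_j\Delta_n$ is conjugate to a subgroup of index at most two in the group generated by $z\mapsto-1/z$ and $z\mapsto z+2\cos(\pi k/n)$, where $1<k<n/2$ and $k$ is prime to $n$. By Hecke's criterion~\cite{Hec}, this group is not discrete. It is Zariski dense, so it is dense in $\SL_2(\R)$. The same is then true of every coset of every finite index subgroup.

Choose a large prime $p$ which splits completely in $K$. By~\cite[Thm~1.1]{Cal}, $\Delta_n$ surjects onto $\SL_2(\OL/p)=\SL_2(\F_p)^d$. So does $\Delta_0$ once $p>[\Delta_n:\Delta_0]$, because the target is generated by elements of order $p$. We can therefore choose $\gamma\in\Delta_0$ of infinite order such that:
\begin{enumerate}
\item $\iota_j\gamma$ is elliptic;
\item $(\operatorname{tr}\gamma)^2-4$ is a non-square modulo one prime above $p$, and a non-zero square modulo the others.
\end{enumerate}
Infinite order can be arranged because the torsion elements have only finitely many traces.

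By (2), the $d$ conjugates of $(\operatorname{tr}\gamma)^2-4$ are independent in $K^\times/K^{\times2}$. Let $\alpha_k$ be an eigenvalue of $\iota_k\gamma$. For each $k$, some Galois automorphism inverts $\alpha_k$ and fixes the other $\alpha_l$. None of these numbers is a root of unity, so they are multiplicatively independent.

Now iterate $\gamma$ on a point of $Z$. The coordinates in which $\gamma$ is hyperbolic converge. By Kronecker's theorem, the remaining coordinates accumulate everywhere on their torus. Thus $Z$ contains an entire circle in the $j$th direction. The set of points of $Z$ whose $j$th circle lies in $Z$ is closed, invariant and non-empty, so it equals $Z$. This holds for every $j\ne1$. The projection of $Z$ to the first factor is surjective because $\Delta_0$ is a lattice. Hence $Z=\PP^1(\R)^d$.

Taking $\Delta_0=\Delta(N)$ for all $N$ gives the adelic statement.
\end{proof}

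\end{document}
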